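\documentclass[12pt, reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tT}{\widetilde{\Theta}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Th}{Th}

\title{Coordinates and equations for moduli of abelian varieties from theta constants of order three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
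If $\Theta$ is a symmetric theta divisor on a complex principally polarized abelian variety $A$ of dimension $g$, then $|3\Theta|$ embeds $A$ in $\PP^{3^g-1}$. The coordinates $P_x$ of the origin, for $x \in \F_3^g$, are the theta constants of order three. The classical theorems which recover $A$ from its theta constants require order at least four, and they are false in order three for some products. We prove that the theta constants of order three determine every indecomposable $A$ of dimension $g \geq 2$, together with $\Theta$ and the level structure. For $g \geq 3$, we prove that they identify the moduli space of these data with an open subscheme of the scheme defined by the condition $\operatorname{rank}(P_{x+y}P_{x-y}) \leq 2^g$. As an application, we characterize multiplication by the Eisenstein integers by the vanishing of theta constants.

\medskip
\noindent
Keywords: abelian variety, theta constant, theta divisor, moduli space, Heisenberg group, determinantal variety\\
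MSC: primary 14K10, 14K25; secondary 11F46, 14M12
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a complex principally polarized abelian variety of dimension $g$ and let $\Theta$ be a symmetric theta divisor on $A$. We call $A$ \emph{indecomposable} if it is not a product of principally polarized abelian varieties of smaller dimension. This holds exactly when $\Theta$ is irreducible.

For $n \geq 3$, the linear system $|n\Theta|$ embeds $A$ in $\PP^{n^g-1}$, and a theta structure singles out a system of coordinates on this space. The coordinates of the origin of $A$ are the \emph{theta constants of order $n$}. They define a map from a finite cover of the moduli space $\cA_g$ to $\PP^{n^g-1}$. One would like to know whether this map is an embedding and which equations define its image. The main known results are these:
\begin{itemize}
\item[-] when $8 \mid n$, Mumford proved that the map is an open immersion into the scheme defined by Riemann's quartic relations \cite{Mumford};
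\item[-] when $4 \mid n$, Igusa proved that it is an embedding \cite{Igusa}; see \cite{Kempf}, \cite{SM} and \cite[Section 8.10]{BL} for other orders and for the study of its differential;
\item[-] when $n=3$ and $g=2$, it is birational onto the Hessian of the Burkhardt quartic if $\Theta$ is even \cite{vdG}, and onto $\PP^3$ if $\Theta$ is odd \cite{Bolognesi}.
\end{itemize}

The order $n=3$ is the smallest for which $|n\Theta|$ is very ample, and it behaves differently from the larger ones. For $n \geq 4$, the image of $A$ is an intersection of quadrics \cite[Section 7.4]{BL}. The same holds for the cube of an ample line bundle without base divisor \cite{PP}, but that hypothesis excludes principal polarizations. For $|3\Theta|$, the statement holds for Jacobians of genus two curves \cite{Barth} and fails for plane cubics. Moreover, the theta constants of order three are constant along some families of products (Remark \ref{Rproducts}). This leaves the following problem.

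\begin{question} \label{Qmain}
Do the theta constants of order three determine an indecomposable principally polarized abelian variety of arbitrary dimension? If they do, which equations take the place of Riemann's relations in Mumford's theorem?
\end{question}

In this paper, we answer both parts. Fix a sign $\epsilon = \pm 1$. Let $\cA_g^\epsilon(3)$ be the moduli space of triples consisting of $A$, a symmetric theta divisor $\Theta$ of parity $\epsilon$, and a symplectic basis of $A[3]$. Let $\cA_g^\epsilon(3)^{\rm ind}$ be the open subset where $A$ is indecomposable. Write $F=\F_3^g$. The theta constants of order three form a vector $P=(P_x)_{x \in F}$ in
\[W^\epsilon=\{T \in \C^F : T_{-x}=\epsilon T_x \text{ for all } x\},\]
and they define a morphism $\Th: \cA_g^\epsilon(3) \to \PP(W^\epsilon)$. For $T \in \C^F$, consider the square matrix
\[M(T)=(T_{x+y}T_{x-y})_{x,y \in F}.\]
Let $\cD_g^\epsilon \subset \PP(W^\epsilon)$ be the subscheme defined by the minors of $M(T)$ of size $2^g+1$.

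\begin{theorem} \label{Tmain}
\
\begin{enumerate}
\item Let $g \geq 2$. The fiber of $\Th$ through any point of $\cA_g^\epsilon(3)^{\rm ind}$ consists of that point alone.
\item Let $g \geq 3$. Then $\Th$ restricts to an open immersion $\cA_g^\epsilon(3)^{\rm ind} \hookrightarrow \cD_g^\epsilon$.
\end{enumerate}
\end{theorem}

Both statements hold at every indecomposable point, with no hypothesis on the non-vanishing of theta constants or on the singularities of $\Theta$. The proof of (1) is constructive: $A$ is the unique irreducible component through $P$ of an intersection of quadrics whose coefficients are the vectors in the kernel of $M(P)$. Part (2) is the analogue in order three of Mumford's theorem. To our knowledge, neither statement was known in arbitrary dimension.

Matrices of the shape $M(T)$ are a familiar tool for modular curves and abelian surfaces \cite{AR, GP}, and our use of products of translated theta functions goes back to Koizumi \cite{Koizumi} and Kempf \cite{Kempf}. The main point of our argument is to let the translation vary along the divisor $[2]^{-1}\Theta$. This turns two tangent space computations into computations of sections of a line bundle on that divisor and on its square.

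An automorphism of small order forces many theta constants to vanish; see \cite{Beauville} for order four and \cite{MT} for the Jacobians of cyclic triple covers. Theorem \ref{Tmain} gives a converse in order three. We say that $A$ has \emph{Eisenstein multiplication} if it has an automorphism $\sigma$ which preserves the polarization and satisfies $1+\sigma+\sigma^2=0$.

\begin{corollary} \label{Cintro}
Let $A$ be indecomposable of dimension $g \geq 2$. Then $A$ has Eisenstein multiplication if and only if, for some symmetric theta divisor and some symplectic basis of $A[3]$, there is a non-zero quadratic form on $\F_3^g$ which is constant on $\{x : P_x \neq 0\}$.
\end{corollary}

Thus, away from products, the unitary Shimura varieties of all signatures for $\Z[e^{2\pi i/3}]$ are described in $\cA_g$ by the vanishing of theta constants. This parallels the theorem of Mumford and Poor on the hyperelliptic locus \cite{Poor}.

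\subsection{Outline of the paper}
\

Section 2: Theta functions, the moduli space, and the divisor $[2]^{-1}\Theta$.

Section 3: The relation between $M(P)$ and the multiplication of sections of $\cO(3\Theta)$.

Section 4: The reconstruction of $A$ from $P$, and the proof of Theorem \ref{Tmain}(1).

Section 5: The tangent space of $\cD_g^\epsilon$, and the proof of Theorem \ref{Tmain}(2).

Section 6: Automorphisms of order three, and the proof of Corollary \ref{Cintro}.

\section{Background}

Our general reference is \cite{BL}.

\subsection{Notation}

Write $e(t)=\exp(2\pi i t)$ and $\omega=e(1/3)$. Let $\Omega$ be a point of the Siegel upper half space, let $\Lambda=\Z^g+\Omega\Z^g$, and let $A=\C^g/\Lambda$. We write elements of $\Lambda$ as $\lambda=p+\Omega q$. Since $2$ is invertible modulo $3$, each $n \in \frac12\Z^g$ has a reduction $\bar n \in F$.

\subsection{Theta functions of order one and two}

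For $m=(m',m'') \in \{0,\frac12\}^{2g}$, let
\[\theta_m(z)=\sum_{n \in m'+\Z^g} e\big(\tfrac12 n\cdot\Omega n+n\cdot(z+m'')\big).\]
Fix a characteristic $\delta$ with $e(2\delta'\cdot\delta'')=\epsilon$. Write $\theta=\theta_\delta$, let $\Theta \subset A$ be its divisor, and let $L=\cO(\Theta)$. Then $\theta(-z)=\epsilon\theta(z)$ and
\[\theta(z+\lambda)=j_\lambda(z)\theta(z), \qquad j_\lambda(z)=\pm e\big(-\tfrac12 q\cdot\Omega q-q\cdot z\big).\]
We identify $\mathrm{H}^0(A,L^n)$ with the space of entire functions with factor of automorphy $j_\lambda^n$.

For $a \in (\frac12\Z/\Z)^g$, let
\[K_a(z)=\sum_{n \in a+\Z^g} e(n\cdot\Omega n+2n\cdot z).\]
These even functions form a basis of $\mathrm{H}^0(A,L^2)$, and the vector $K(z)=(K_a(z))_a$ is never zero. Define a non-degenerate bilinear form $B$ and operators $J_\lambda$ on $\C^{2^g}$ by
\[B(v,w)=\sum_a e(2a\cdot\delta'')\,v_a w_{a+\delta'}, \qquad (J_\lambda v)_a=e(a\cdot p)\,v_{a+q/2}.\]
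The addition formula and the transformation under half periods read
\begin{align}
\theta(z+w)\theta(z-w)&=B(K(z),K(w)), \label{Eadd}\\
K(z+\lambda/2)&=e\big(-\tfrac14 q\cdot\Omega q-q\cdot z\big)J_\lambda K(z). \label{Ehalf}
\end{align}
The operator $J_\lambda$ depends only on $\lambda$ modulo $2\Lambda$. These $4^g$ operators span the matrix algebra, and $B(J_\lambda v,J_\lambda w)=\pm B(v,w)$ with a sign independent of $v$ and $w$.

\subsection{Theta constants of order three} \label{Sthree}

The space $H=\mathrm{H}^0(A,L^3)$ has the basis
\[X_x(z)=\sum_{n \in \delta'+\Z^g,\ \bar n=x} e\big(\tfrac16 n\cdot\Omega n+n\cdot(z+\delta'')\big), \qquad x \in F.\]
For $s \in H$, write $s^*(z)=s(-z)$. Then $X_x^*=\epsilon X_{-x}$. We use this basis to identify the dual space $H^\vee$ with $\C^F$. Then $W^\epsilon$ consists of the functionals which vanish on the odd functions in $H$, and $P=(X_x(0))_x$ is the functional $s \mapsto s(0)$. Let $H_0 \subset H$ be the kernel of $P$.

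By the theorem of Lefschetz, the $X_x$ define a closed immersion $\varphi:A \to \PP(\C^F)$. Under $\varphi$, translation by $(p+\Omega q)/3$ is induced by the projective transformation
\[h_{p,q}:(T_x)_x \longmapsto (\omega^{p\cdot x}T_{x+q})_x,\]
and $[-1]$ is induced by $\iota:(T_x)_x \mapsto (T_{-x})_x$. These properties characterize $\varphi$ among the embeddings given by $|3\Theta|$. Indeed, the group of the $h_{p,q}$ is its own centralizer in ${\rm PGL}(\C^F)$, and its only element commuting with $\iota$ is the identity. So $\varphi$ depends only on $A$, on $\Theta$, and on the symplectic basis of $A[3]$.

The space $\cA_g^\epsilon(3)$ is the quotient of the Siegel upper half space by the stabilizer of $\delta$ in the principal congruence subgroup of level $3$. It is a smooth irreducible quasi-projective variety of dimension $g(g+1)/2$. The morphism $\Th$ sends a triple to $\varphi(0)=[P]$.

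\begin{remark} \label{Rproducts}
If $g=1$ and $\epsilon=-1$, then $W^\epsilon$ is a line, so $[P]$ does not depend on the elliptic curve. The vector $P$ of a product is the tensor product of the vectors of the factors. Hence $\Th$ has fibers of positive dimension for every $g \geq 2$ and both parities.
\end{remark}

\subsection{The divisor $[2]^{-1}\Theta$}

We need the following result on singularities.

\begin{theorem}[Ein--Lazarsfeld {\cite[Theorem 1]{EL}}] \label{TEL}
An irreducible theta divisor is normal and has rational singularities.
\end{theorem}

Let $\tT \subset A$ be the divisor of $\alpha \mapsto \theta(2\alpha)$. We also write $\alpha \in \tT$ for a vector $\alpha \in \C^g$ with $\theta(2\alpha)=0$. The group $A[2]$ acts on the sections of $[2]^*L$, over $A$ or over $\tT$, by
\[f(\alpha) \longmapsto j_\lambda(2\alpha)^{-1}f(\alpha+\lambda/2).\]

\begin{lemma} \label{Lsections}
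Let $A$ be indecomposable and $g \geq 2$.
\begin{enumerate}
\item The divisor $\tT$ is normal and irreducible, and it is not a translate of $\Theta$.
\item The functions $\theta_m(2\alpha)$ for $m \neq \delta$ and $(\partial_i\theta)(2\alpha)$ for $1 \leq i \leq g$ form a basis of $\mathrm{H}^0(\tT,[2]^*L)$. The group $A[2]$ acts on the former by its $4^g-1$ non-trivial characters and fixes the latter.
\end{enumerate}
\end{lemma}

\begin{proof}
The divisor $\tT$ is \'etale over $\Theta$, so it is normal by Theorem \ref{TEL}. It is ample, so it is connected, and hence irreducible. Its class is four times that of $\Theta$. This proves (1).

The eigenspaces of $A[2]$ in $\mathrm{H}^0(\tT,[2]^*L)$ are the spaces $\mathrm{H}^0(\Theta,L\otimes N)$ with $N \in \Pic^0(A)[2]$. Consider the sequence $0 \to N \to L\otimes N \to (L\otimes N)|_\Theta \to 0$. If $N$ is non-trivial, it has no cohomology, so the eigenspace is the line spanned by the corresponding $\theta_m(2\alpha)$. If $N$ is trivial, the eigenspace is $\mathrm{H}^0(\Theta,L) \simeq \mathrm{H}^1(A,\cO_A)$, and the partial derivatives of $\theta$ form its standard basis.
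\end{proof}

\section{The matrix $M(P)$ and products of sections}

We now express the multiplication map $H \otimes H \to \mathrm{H}^0(A,L^6)$ in terms of $M(P)$. We then introduce a family of sections which spans $H_0$. In this section, $A$ may be decomposable.

\subsection{The multiplication map}

The space $\mathrm{H}^0(A,L^6)$ has the basis
\[Y_{a,x}(z)=\sum_{n \in a+\Z^g,\ \bar n=x} e\big(\tfrac13 n\cdot\Omega n+2n\cdot z\big), \qquad a \in (\tfrac12\Z/\Z)^g,\ x \in F.\]
Define $k_a \in \C^F$ by $k_a(x)=Y_{a,x}(0)$, and let $V \subset \C^F$ be the span of the $k_a$. To a bilinear form $b$ on $H$, attach the matrix $[b]$ whose entry in row $x$ and column $y$ is $b(X_{x+y},X_{x-y})$. The map $b \mapsto [b]$ is a linear bijection.

\begin{lemma} \label{Lmult}
\
\begin{enumerate}
\item The matrix $M(P)$ has rank $2^g$. Its row space and its column space both equal $V$.
\item The rows of $[b]$ lie in $V$ if and only if $b(s,t)=\ell(st)$ for a functional $\ell$ on $\mathrm{H}^0(A,L^6)$.
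\item The columns of $[b]$ lie in $V$ if and only if $b(s,t)=\ell(st^*)$ for such a functional $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use two instances of the classical multiplication formula:
\begin{align}
X_{x+y}(z)X_{x-y}(z)&=\sum_a e(2a\cdot\delta'')\,Y_{a,x}(z)\,k_{a+\delta'}(y), \label{E33}\\
\theta(z)K_a(z)&=e(2a\cdot\delta'')\sum_{x} k_{a+\delta'}(x)\,X_x(z). \label{E12}
\end{align}
Let $n_1,n_2$ be the summation indices of the two series on the left. Then \eqref{E33} follows by passing to the indices $(n_1+n_2)/2$ and $(n_1-n_2)/2$. For \eqref{E12}, pass to $n_1+2n_2$ and $n_1-n_2$. These run over all pairs in $(\delta'+\Z^g)\times(a+\delta'+\Z^g)$ with equal reductions in $F$.

The functions $\theta K_a$ are linearly independent, so \eqref{E12} shows that the $k_a$ are linearly independent. Setting $z=0$ in \eqref{E33} now gives (1).

By \eqref{E33}, the matrix of the form $\ell(st)$ has rows $\sum_a e(2a\cdot\delta'')\ell(Y_{a,x})k_{a+\delta'}$. The numbers $\ell(Y_{a,x})$ can be chosen freely, which gives (2). The matrix of the form $(s,t) \mapsto b(s,t^*)$ is $\epsilon$ times the transpose of $[b]$, so (3) follows from (2).
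\end{proof}

In particular, $\Th$ factors through $\cD_g^\epsilon$. For $D \in H^\vee$, define
\[b_D(s,t)=s(0)D(t)+D(s)t(0).\]
The derivative of $T \mapsto M(T)$ at $P$ in the direction $D$ is $[b_D]$.

\subsection{A family of sections}

For $\alpha \in \C^g$, define the vector of functions
\[S_\alpha(z)=\theta(z+2\alpha)K(\alpha-z).\]
Its entries $S_{\alpha,a}$ belong to $H$, and they belong to $H_0$ if $\alpha \in \tT$. By \eqref{Eadd}, \eqref{Ehalf} and the parity of $\theta$,
\begin{align}
S_{\alpha+\lambda/2}&=j_\lambda(2\alpha)\,e\big(-\tfrac14 q\cdot\Omega q-q\cdot\alpha\big)J_\lambda S_\alpha, \label{ES}\\
B(S_\alpha,S_\beta)&=\theta(\alpha-\beta)\,U_{\alpha,\beta}, \label{EU}\\
S_\beta^*&=\epsilon S_{-\beta}, \label{Estar}
\end{align}
where $U_{\alpha,\beta}(z)=\theta(z+2\alpha)\theta(z+2\beta)\theta(\alpha+\beta-2z)$ belongs to $\mathrm{H}^0(A,L^6)$. The factor in \eqref{ES} does not involve $z$, so this rule is preserved when a functional on $H$ is applied to the entries. It differs from the rule \eqref{Ehalf} for $K(\alpha)$ only by the factor $j_\lambda(2\alpha)$.

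\begin{lemma} \label{Lspan}
The sections $S_{\alpha,a}$ with $\alpha \in \tT$ span $H_0$.
\end{lemma}

\begin{proof}
Suppose that $D \in H^\vee$ vanishes on these sections. Since $\tT$ is reduced, $D(S_\alpha)=\theta(2\alpha)f(\alpha)$ for an entire vector valued function $f$. By \eqref{ES}, the function $f$ satisfies the rule \eqref{Ehalf}. The rule for $q=0$ gives Fourier expansions
\[f_a(\alpha)=\sum_{n \in a+\Z^g} c_n\, e(n\cdot\Omega n+2n\cdot\alpha),\]
and the rule for $p=0$ gives $c_{n+q/2}=c_n$. So $f=cK$ for a constant $c$, and $D-cP$ vanishes on $S_{\alpha,a}$ for every $\alpha \in \C^g$.

Translation by $\lambda/3$ carries the divisor of $S_{\alpha,a}$ to that of $S_{\alpha+\lambda/3,a}$. Hence the span of all the $S_{\alpha,a}$ is stable under the theta group of $L^3$, which acts irreducibly on $H$. This span is therefore $H$, and $D=cP$.
\end{proof}

\section{Recovering the abelian variety from its theta constants}

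Let $Z_P \subset \PP(\C^F)$ be the subscheme defined by the quadrics
\[\sum_{y \in F} v_y\,T_{x+y}T_{x-y}, \qquad x \in F,\ v \in \ker M(P).\]
It depends only on $[P]$. By Lemma \ref{Lmult}(1), its equations say that the rows of $M(T)$ lie in $V$. Thus $\varphi(A) \subset Z_P$ by \eqref{E33}. In this section, we show that the two schemes agree near $[P]$.

\begin{lemma} \label{Lfirst}
Let $A$ be indecomposable and $g \geq 2$. Suppose that $D \in H^\vee$ satisfies $b_D(s,t)=\ell(st)$ for a functional $\ell$ on $\mathrm{H}^0(A,L^6)$. Then there are $c \in \C$ and $v \in \C^g$ such that $D(s)=c\,s(0)+(\partial_v s)(0)$ for all $s \in H$.
\end{lemma}

\begin{proof}
Let $\alpha \in \tT$ and $\beta \in \C^g$. Apply $\ell$ to \eqref{EU}. Since $S_\alpha(0)=0$ and $S_\beta(0)=\theta(2\beta)K(\beta)$, we obtain
\[\theta(2\beta)\,B(D(S_\alpha),K(\beta))=\theta(\alpha-\beta)\,\ell(U_{\alpha,\beta}).\]
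By Lemma \ref{Lsections}(1), the divisors $\tT$ and $\Theta+\alpha$ have no common component. So the section $\beta \mapsto B(D(S_\alpha),K(\beta))$ of $L^2$ is divisible by $\theta(\alpha-\beta)$. The quotient is a section of a translate of $L$, and is therefore a constant multiple of $\theta(\alpha+\beta)$. By \eqref{Eadd} and the non-degeneracy of $B$,
\[D(S_\alpha)=\gamma(\alpha)K(\alpha)\]
for a scalar $\gamma(\alpha)$.

Since $K$ has no zeros, $\gamma$ is holomorphic on $\tT$. By \eqref{Ehalf} and \eqref{ES}, it is a section of $[2]^*L$ which is fixed by $A[2]$. Lemma \ref{Lsections}(2) gives $\gamma(\alpha)=(\partial_v\theta)(2\alpha)$ for some $v \in \C^g$. On the other hand,
\begin{equation} \label{Eder}
(\partial_v S_\alpha)(0)=(\partial_v\theta)(2\alpha)K(\alpha) \qquad \text{for } \alpha \in \tT.
\end{equation}
By Lemma \ref{Lspan}, the functional $s \mapsto D(s)-(\partial_v s)(0)$ vanishes on $H_0$, so it is a multiple of $P$.
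\end{proof}

\begin{proposition} \label{Pcomponent}
Let $A$ be indecomposable and $g \geq 2$. Then $Z_P$ is smooth of dimension $g$ at $[P]$, and $\varphi(A)$ is its only irreducible component through $[P]$.
\end{proposition}

\begin{proof}
A vector $D$ is tangent at $P$ to the affine cone over $Z_P$ exactly when the rows of $[b_D]$ lie in $V$. By Lemmas \ref{Lmult}(2) and \ref{Lfirst}, these vectors form a space of dimension at most $g+1$. Since $Z_P$ contains the $g$-dimensional variety $\varphi(A)$, which passes through $[P]$, both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmain}(1)]
Let $A$ be indecomposable. Suppose that a second triple, with abelian variety $A'$, line bundle $L'$ and embedding $\varphi'$, has the same image $[P]$. Then $\varphi'(A')$ is an irreducible subvariety of $Z_P$ of dimension $g$ through $[P]$. By Proposition \ref{Pcomponent}, it equals $\varphi(A)$.

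The isomorphism $\psi=\varphi^{-1}\circ\varphi'$ preserves the origin. It matches the two bases of the $3$-torsion, because both embeddings send the point with coordinates $(p,q)$ to $h_{p,q}[P]$. Finally, the line bundle $\psi^*L\otimes L'^{-1}$ has trivial cube, so it lies in $\Pic^0(A')$. It is symmetric, so its square is also trivial. Hence $\psi^*L \simeq L'$, and $\psi$ is an isomorphism of triples.
\end{proof}

\section{Equations for the moduli space}

In this section, $A$ is indecomposable and $g \geq 3$. We bound the tangent space of $\cD_g^\epsilon$ at $[P]$. By Lemma \ref{Lmult}, this leads to the bilinear forms on $H_0$ which factor through both products $st$ and $st^*$. We classify these in Section \ref{Sforms} and deduce Theorem \ref{Tmain}(2) in Section \ref{Stangent}. A geometric lemma used in the classification is proved in Section \ref{Sfour}.

\subsection{Forms which factor through both products} \label{Sforms}

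Let $R \subset \frac12\Lambda$ be a set of representatives for the non-zero points of $A[2]$.

\begin{proposition} \label{Pforms}
Let $b$ be a bilinear form on $H_0$. Suppose that there are functionals $\ell$ and $\ell'$ on $\mathrm{H}^0(A,L^6)$ with $b(s,t)=\ell(st)=\ell'(st^*)$ for all $s,t \in H_0$. Then there are constants $c_\eta$ and $c_{ij}=c_{ji}$ such that
\[b(s,t)=\sum_{\eta \in R} c_\eta\, s(\eta)t(\eta)+\sum_{i,j} c_{ij}\,(\partial_i s)(0)(\partial_j t)(0).\]
\end{proposition}

\begin{proof}
For any bilinear form $b$ on $H_0$ and for $\alpha,\beta \in \tT$, set
\[E_b(\alpha,\beta)=\sum_a e(2a\cdot\delta'')\,b(S_{\alpha,a},S_{\beta,a+\delta'}), \qquad
G_b(\alpha,\beta)=\frac{E_b(\alpha,\beta)}{\theta(\alpha+\beta)\theta(\alpha-\beta)}.\]
The denominator equals $B(K(\alpha),K(\beta))$. It is not identically zero on $\tT\times\tT$, by Lemma \ref{Lsections}(1).

\smallskip
\noindent\textbf{Claim 1:} The linear map $b \mapsto G_b$ is injective.

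\smallskip
\noindent\textbf{Proof of Claim 1:} Suppose that $E_b=0$. Replace $\alpha$ by $\alpha+\lambda/2$ and use \eqref{ES}. Since the $J_\lambda$ span the matrix algebra and $B$ is non-degenerate, it follows that $b(S_{\alpha,a},S_{\beta,a'})=0$ for all $a,a'$. Then $b=0$ by Lemma \ref{Lspan}.

\smallskip
\noindent\textbf{Claim 2:} If $b$ satisfies the hypothesis, then $G_b$ is a linear combination of the functions
\begin{equation} \label{Ebasis}
\theta_m(2\alpha)\theta_m(2\beta) \quad (m \neq \delta), \qquad (\partial_i\theta)(2\alpha)(\partial_j\theta)(2\beta).
\end{equation}

\smallskip
\noindent\textbf{Proof of Claim 2:} By \eqref{EU} and \eqref{Estar},
\[E_b(\alpha,\beta)=\theta(\alpha-\beta)\,\ell(U_{\alpha,\beta})=\epsilon\,\theta(\alpha+\beta)\,\ell'(U_{\alpha,-\beta}).\]
So $G_b$ is holomorphic outside the locus in $\tT\times\tT$ where $\theta(\alpha+\beta)$ and $\theta(\alpha-\beta)$ both vanish. The isogeny $(\alpha,\beta) \mapsto (\alpha+\beta,\alpha-\beta)$ maps this locus into
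\[\Sigma=\{(u,w) \in \Theta\times\Theta : u+w \in \Theta,\ u-w \in \Theta\}.\]
Lemma \ref{Lfour} below shows that $\dim\Sigma \leq 2g-4$. Since $\tT\times\tT$ is normal of dimension $2g-2$, the function $G_b$ is holomorphic everywhere.

Suppose that $\lambda \equiv \mu \bmod 2\Lambda$, so that $J_\lambda=J_\mu$. Comparing \eqref{ES} with \eqref{Ehalf} gives
\[G_b(\alpha+\lambda/2,\beta+\mu/2)=j_\lambda(2\alpha)\,j_\mu(2\beta)\,G_b(\alpha,\beta).\]
Thus $G_b$ is a section of $[2]^*L\boxtimes[2]^*L$ on $\tT\times\tT$ which is fixed by the diagonal action of $A[2]$. The claim follows from the K\"unneth formula and Lemma \ref{Lsections}(2).

\smallskip
\noindent\textbf{Claim 3:} Up to non-zero constants, the functions \eqref{Ebasis} are the functions $G$ attached to the forms $s(\eta)t(\eta)$ and $(\partial_i s)(0)(\partial_j t)(0)$.

\smallskip
\noindent\textbf{Proof of Claim 3:} For the derivatives, this is \eqref{Eder}. Let $\eta=-\lambda/2$, and let $m \equiv \delta+(q/2,p/2) \bmod \Z^{2g}$. Shifting the summation index shows that $e(-q\cdot\alpha)\,\theta(2\alpha-\lambda/2)$ is a non-zero constant times $\theta_m(2\alpha)$. By \eqref{Ehalf}, the vector $S_\alpha(\eta)$ is then a non-zero constant times $\theta_m(2\alpha)J_\lambda K(\alpha)$. The claim follows because $J_\lambda$ preserves $B$ up to sign.

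\smallskip
The three claims give the formula for $b$. Since $b(s,t)=\ell(st)$ is symmetric, we may replace $(c_{ij})$ by its symmetric part.
\end{proof}

\subsection{The tangent space of the determinantal scheme} \label{Stangent}

\begin{proposition} \label{Ptangent}
The tangent space at $P$ to the affine cone over $\cD_g^\epsilon$ is contained in the span of $P$ and the functionals $s \mapsto (\partial_i\partial_j s)(0)$.
\end{proposition}

\begin{proof}
Let $D \in W^\epsilon$ be a tangent vector. At a matrix of rank exactly $r$, the tangent space to the scheme of matrices of rank at most $r$ consists of the sums $N_1+N_2$, where the rows of $N_1$ lie in its row space and the columns of $N_2$ lie in its column space. We apply this to $M(P)$ and its derivative $[b_D]$. By Lemma \ref{Lmult}, there are functionals $\ell_1,\ell_2$ such that
\begin{equation} \label{Etwo}
b_D(s,t)=\ell_1(st)+\ell_2(st^*) \qquad \text{for all } s,t \in H.
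\end{equation}
The left side vanishes on $H_0\times H_0$. So Proposition \ref{Pforms} applies to the form $\ell_1(st)=-\ell_2(st^*)$ on $H_0$, and provides constants $c_\eta$ and $c_{ij}$.

For an entire function $u$, write $\Delta(u)=\sum_{i,j}c_{ij}(\partial_i\partial_j u)(0)$. For $s,t \in H_0$,
\[\tfrac12\Delta(st)=\sum_{i,j}c_{ij}(\partial_i s)(0)(\partial_j t)(0)=-\tfrac12\Delta(st^*).\]
For $\eta \in R$, quasi-periodicity gives a sign $\chi(\eta)$ with $t^*(\eta)=\chi(\eta)t(\eta)$ for all $t \in H$. It follows that the functionals
\begin{align*}
\ell_1'(u)&=\ell_1(u)-\sum_\eta c_\eta u(\eta)-\tfrac12\Delta(u),\\
\ell_2'(u)&=\ell_2(u)+\sum_\eta c_\eta\chi(\eta)u(\eta)-\tfrac12\Delta(u)
\end{align*}
both vanish on all products of two elements of $H_0$. A symmetric form on $H$ which vanishes on $H_0\times H_0$ equals $b_{D'}$ for some $D' \in H^\vee$. Therefore Lemma \ref{Lfirst} applies to the forms $\ell_1'(st)$ and $\ell_2'(st)$.

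Now let $s,t \in H$ be even functions. Their first derivatives vanish at $0$. By Lemma \ref{Lfirst}, we get $(\ell_1'+\ell_2')(st)=2c\,s(0)t(0)$ for a constant $c$ independent of $s$ and $t$. Also $(1-\chi(\eta))t(\eta)=0$, since $t^*=t$. Substituting in \eqref{Etwo} gives
\[b_D(s,t)=2c\,s(0)t(0)+\Delta(st)=s(0)\big(c\,t(0)+\Delta(t)\big)+\big(c\,s(0)+\Delta(s)\big)t(0).\]
As $P$ is non-zero on the even functions, $D$ and $cP+\Delta$ agree on them. Both vanish on the odd functions, so $D=cP+\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmain}(2)]
Let $d=g(g+1)/2$ and let $[P]$ be the image of an indecomposable point. By Theorem \ref{Tmain}(1), the scheme $\cD_g^\epsilon$ has dimension at least $d$ at $[P]$. By Proposition \ref{Ptangent}, its tangent space there has dimension at most $d$. So it is smooth of dimension $d$ at $[P]$. An injective morphism between smooth complex varieties of the same dimension is an open immersion, which completes the proof.
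\end{proof}

\subsection{An intersection of four divisors} \label{Sfour}

It remains to prove the bound used in Claim 2. This is the step which requires $g \geq 3$.

\begin{lemma} \label{Lfour}
The set $\Sigma=\{(u,w) \in \Theta\times\Theta : u\pm w \in \Theta\}$ has dimension at most $2g-4$.
\end{lemma}

\begin{proof}
Suppose that $Z$ is a component of $\Sigma$ of dimension at least $2g-3$. Its fiber $Z_u$ over $u \in \Theta$ lies in $\Theta\cap(\Theta+u)\cap(\Theta-u)$. This fiber has dimension at most $g-2$ if $u \neq 0$, and at most $g-1<2g-3$ if $u=0$. Hence $Z$ dominates $\Theta$, and for general $u$ the fiber $Z_u$ has pure dimension $g-2 \geq 1$.

Let $Y \to \Theta$ be a resolution of singularities. By Theorem \ref{TEL} and the vanishing of $\mathrm{H}^i(A,L^{-1})$ for $i \leq 2$, we have $\mathrm{H}^1(Y,\cO_Y)=\mathrm{H}^1(A,\cO_A)$. If $N \in \Pic^0(A)$ is non-trivial, then the normality of $\Theta$ and the restriction sequences give
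\[h^0(Y,N)=h^0(\Theta,N)=0, \qquad h^0(Y,L\otimes N)=h^0(\Theta,L\otimes N)=1.\]
So $\Pic^0(A) \to \Pic^0(Y)$ is an isomorphism, and $Y \to A$ is the Albanese map.

For $v \in A$, let $\xi_v \in \Pic(Y)$ be the class of the pullback of $\cO(\Theta+v)$. We identify $A$ with $\Pic^0(Y)$ by $v \mapsto \xi_v-\xi_0$. For $v \neq 0$, the pullback $C_v$ of $\Theta+v$ is the only effective divisor in the class $\xi_v$.

For general $u \in \Theta$, let $Z_u'$ be the strict transform of $Z_u$ in $Y$. Then $C_u-Z_u'$ and $C_{-u}-Z_u'$ are effective. The rational map $u \mapsto [Z_u']$ from $\Theta$ to a component of $\Pic(Y)$ factors through the Albanese variety. So there is an endomorphism $f$ of $A$ with
\[[Z_u']-[Z_{u'}']=f(u-u')\]
for general $u,u' \in \Theta$. The effective divisor $Z_u'+(C_{\pm u'}-Z_{u'}')$ thus has class $\xi_v$, where $v=\pm u'+f(u-u')$. If $v \neq 0$, this divisor must be $C_v$, and so $Z_u \subset \Theta+v$. That inclusion is trivially true if $v=0$. Letting $u'$ vary, we conclude that
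\begin{equation} \label{Einclusion}
Z_u-f(u)-h(\Theta) \subset \Theta \qquad \text{for } h=1-f \text{ and for } h=-1-f.
\end{equation}

If $h$ is an isogeny, then $h(\Theta)$ is a divisor. By \eqref{Einclusion}, infinitely many points of $A$ translate $-h(\Theta)$ onto $\Theta$. This is impossible, because $\Theta$ has trivial stabilizer.

So the fibers of $h$ have positive dimension. Each of them meets the ample divisor $\Theta$, and hence $h(\Theta)=h(A)$. By \eqref{Einclusion}, the set $Z_u+h(A)$ lies in a translate of $\Theta$. Since $\Theta$ is irreducible and is not stable under any non-zero abelian subvariety, this set has dimension $g-2$. Thus each component of $Z_u$ is stable under $h(A)$. This holds for both choices of $h$. Their difference is $2$, so their images generate $A$. Then $Z_u=A$, which is absurd.
\end{proof}

\subsection{Small dimensions}

For $T \in W^\epsilon$, the entries of $M(T)$ are unchanged when $x$ or $y$ is negated, and the transpose of $M(T)$ is $\epsilon M(T)$. So $M(T)$ can be replaced by a symmetric or skew-symmetric matrix of size $(3^g+1)/2$.

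\begin{example}
When $g=2$, the scheme $\cD_2^+$ is a hypersurface of degree $10$ in $\PP^4$, and $\cD_2^-=\PP^3$ because a skew-symmetric matrix of size $5$ has rank at most $4$. This agrees with \cite{vdG} and \cite{Bolognesi}. When $g=3$, Theorem \ref{Tmain} describes the moduli spaces of Jacobians of genus $3$ with a symmetric theta divisor and a level $3$ structure. They are open subschemes of the loci in $\PP^{13}$ and $\PP^{12}$ where a $14\times14$ matrix of quadratic monomials has rank at most $8$.
\end{example}

Theorem \ref{Tmain} shows that the closure of the image of $\Th$ is an irreducible component of $\cD_g^\epsilon$. It gives no information about other components, and Proposition \ref{Pcomponent} says nothing about the components of $Z_P$ which miss $[P]$. We do not answer the following.

\begin{question}
Is $\cD_g^\epsilon$ irreducible? Is $Z_P=\varphi(A)$ for every indecomposable $A$ of dimension $g \geq 3$?
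\end{question}

\section{Eisenstein multiplication}

We now apply Theorem \ref{Tmain}(1) to two level structures on the same abelian variety.

Let $Q$ be a quadratic form on $F$, and let $S$ be the symmetric matrix with $Q(x+y)-Q(x)-Q(y)=x\cdot Sy$. Let $d_Q$ be the projective transformation $(T_x)_x \mapsto (\omega^{Q(x)}T_x)_x$. It commutes with $\iota$, and
\[d_Q^{-1}\,h_{p,q}\,d_Q=h_{p+Sq,\,q}.\]
Let $\gamma_Q$ be the symplectic automorphism $(p,q) \mapsto (p+Sq,q)$ of $A[3]$. By the characterization in Section \ref{Sthree}, $d_Q\circ\varphi$ is the embedding attached to $(A,\Theta)$ when the basis of $A[3]$ is changed by $\gamma_Q$. Moreover, $d_Q$ fixes $[P]$ exactly when $Q$ is constant on $\{x : P_x \neq 0\}$.

\begin{proof}[Proof of Corollary \ref{Cintro}]
Suppose that $Q \neq 0$ is constant on $\{x : P_x \neq 0\}$. Then the two level structures have the same image under $\Th$. By Theorem \ref{Tmain}(1), there is an automorphism $\sigma$ of $(A,\Theta)$ which acts on $A[3]$ as $\gamma_Q$. In particular, $\sigma \neq 1$.

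An automorphism of a polarized abelian variety which is trivial on the $3$-torsion is the identity, so $\sigma^3=1$. On $A[3]$, we have $1+\sigma+\sigma^2=(\gamma_Q-1)^2=0$. Therefore $\pi=(1+\sigma+\sigma^2)/3$ is an endomorphism of $A$. It is idempotent and fixed by the Rosati involution. So $A=\pi(A)\times(1-\pi)(A)$ as a principally polarized abelian variety, and indecomposability forces $\pi \in \{0,1\}$. Since $\sigma\pi=\pi$ and $\sigma \neq 1$, we get $\pi=0$.

Conversely, suppose that $\sigma$ preserves the polarization and $1+\sigma+\sigma^2=0$. It permutes the $4^g$ symmetric theta divisors, and $4^g \equiv 1 \bmod 3$, so it fixes one of them. Take this divisor as $\Theta$.

Since $(1-\sigma)^2=-3\sigma$, the kernel of $1-\sigma$ has order $3^g$ and equals $(1-\sigma)A[3]$. The Weil pairing is $\sigma$-invariant, so $\ker(1-\sigma)$ is orthogonal to $(1-\sigma)A[3]$. Hence this kernel is a maximal isotropic subgroup of $A[3]$. Choose a symplectic basis in which it is the subgroup $q=0$. Then $\sigma$ acts on $A[3]$ as $\gamma_Q$ for a non-degenerate quadratic form $Q$. The two level structures are isomorphic by means of $\sigma$, so $d_Q$ fixes $[P]$. Thus $Q$ is constant on $\{x : P_x \neq 0\}$.
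\end{proof}

\end{document}
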